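# Multilinear singular integrals with kernels in $L\log L$ and $H^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the multilinear version of the Calderón–Zygmund $L\log L$ theorem. It holds in every dimension, for every degree of multilinearity, and for maximal truncations, and it includes the target $L^1$ and inputs in $L^\infty$. The class $L\log L$ and the restriction $p\ge1$ are sharp. In the open Banach range we also treat kernels in the Hardy space of the sphere.

## 1. Introduction

Let $m\ge2$, $n\ge1$ and $d=mn$. Let $S$ be the unit sphere of $\mathbb R^d=(\mathbb R^n)^m$, and write $y'=y/|y|$. For $\Omega\in L^1(S)$ with mean zero, put
$$
T^{\epsilon,R}_\Omega(\vec f)(x)=\int_{\epsilon<|y|<R}\frac{\Omega(y')}{|y|^{d}}\prod_{i=1}^m f_i(x-y_i)\,dy,
\qquad T^*_\Omega(\vec f)=\sup_{0<\epsilon<R<\infty}|T^{\epsilon,R}_\Omega(\vec f)|.
$$
Let $T_\Omega$ denote the principal value. Throughout, $1<p_1,\dots,p_m\le\infty$ and $1/p=\sum_{i=1}^m1/p_i$.

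In the linear case, Calderón and Zygmund (1956) proved boundedness for $\Omega\in L\log L$. Connett and Ricci–Weiss (1979) extended this to $\Omega\in H^1(S)$. The problem is whether these theorems hold for $m\ge2$.

### Previous results

This account is from memory, as I could not search the literature.

* Coifman and Meyer (1975) treated $m=2$, $n=1$ and $\Omega$ of bounded variation.
* For $m=2$, Grafakos–He–Honzík [2] treated $\Omega\in L^\infty$ and $L^2$. Grafakos–He–Slavíková [3] and He–Park reached $L^q$ with $q>4/3$. Grafakos–He–Honzík–Park treated general $m$ with $q\ge2$.
* Dosidis and Slavíková [4] reached every $q>1$ for all $m$, when $1/p+(m-1)/q<m$. Park [5] treated $T_\Omega^*$ for $q>1$.
* For $m=2$, Dosidis, Park and Slavíková [6] reached $L(\log L)^A$ with an exponent $A>1$. As I recall it, $A=1+\max(1/p_1,1/p_2,1/p')$.
* For $m=2$, $n=1$, the method of rotations [7] reduces $H^1$ kernels to uniform bounds for bilinear Hilbert transforms (Grafakos–Li, Uraltsev–Warchalski). I regard the bound for $T_\Omega$ in this case, with $1<p_1,p_2,p<\infty$, as known. For other $(m,n)$ this route would require uniform bounds for triangular or trilinear Hilbert transforms.

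### New results

**Theorem A.** *Let $1\le p<\infty$, and let $\Omega\in L\log L(S)$ have mean zero. Then*
$$\|T_\Omega^*(\vec f)\|_p\le C\|\Omega\|_{L\log L}\prod_{i=1}^m\|f_i\|_{p_i}.$$

An *atom of size* $\rho\in(0,1]$ is a mean-zero function on $S$, bounded by $\rho^{1-d}$ and supported in a cap $\{|\theta-\theta^0|\le2\rho\}$. The mean-zero functions in $H^1(S)$ are the sums $\sum\lambda_l\Omega_l$ of atoms with $\sum|\lambda_l|<\infty$, normed by $\inf\sum|\lambda_l|$. This class is strictly larger than the mean-zero part of $L\log L$.

**Theorem B.** *Let $p>1$ and $p_1,\dots,p_m<\infty$, and let $\Omega\in H^1(S)$ have mean zero. Then*
$$\|T_\Omega^*(\vec f)\|_p\le C\|\Omega\|_{H^1}\prod_{i=1}^m\|f_i\|_{p_i}.$$

In both theorems, if all $p_i$ are finite, the density of $C_c^\infty$ gives convergence of the truncations almost everywhere and in $L^p$.

Examples of known type (Weiss–Zygmund and [4]) show that Theorem A is sharp. We include them for completeness.

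**Proposition C.**

1. *Let $\Phi:[0,\infty)\to[0,\infty)$ satisfy $\liminf_{t\to\infty}\Phi(t)/(t\log t)=0$. There is a mean-zero $\Omega\in L^1$ with $\int\Phi(|\Omega|)<\infty$ such that $T_\Omega$ is unbounded for every tuple of exponents in Theorem A.*
2. *The inequality of Theorem A fails whenever $p<1$.*

I make no claim about $H^1$ kernels when $p=1$ or some $p_i=\infty$.

### Method and credit

The key idea of the source paper, by Choi, Lee, Seo and Woo [1, Proposition 2.3 and Lemma 2.4], has two steps. A translate of a band-limited function is dominated by shifted averages. The level sets of the shifted maximal function are then covered by chains of translates of maximal dyadic cubes. A shift by $2^N$ wavelengths gives a chain of about $N$ cubes. The covering also appears in work of Muscalu–Schlag and Heo–Hong–Yang, and shifted operators were applied to the present problem in [4, 6].

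Using this separately on $N$ frequency octaves costs a factor $N$ for the sum and a further power of $N$ for the shift. We instead treat the $N$ octaves as one block and split the scales into about $N$ residue classes. Within one class, the blocks are orthogonal **and the chain collapses to two cubes**. The total cost is $N$, which is exactly what $L\log L$ allows.

Separation of scales is familiar from work of Figiel and Bourgain. I also use the vector-valued argument of Duoandikoetxea–Rubio de Francia, the martingale proof of Fefferman's inequality (see Garsia's book), and the schemes of Al-Salman–Pan and Fan–Pan for decomposing $\Omega$. The exponent $2m/(m-1)$ in Lemma 5 is known from [3] and its multilinear sequels. Theorem B combines Lemma 5, which is uniform over atoms, with the method of rotations.

## 2. Set-up

Implicit constants depend only on $m$, $n$ and the exponents. Let $M$ be the Hardy–Littlewood maximal operator. Put $p_0=p'$ and $y_0=0$. Then $1<p_i\le\infty$ for $0\le i\le m$, and $\sum_{i=0}^m1/p_i=1$.

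By Minkowski's inequality, the truncated integrals converge absolutely for almost every $x$. By dominated convergence and Fatou's lemma, we may assume that the $f_i$ are bounded and compactly supported.

For $\omega\in L^1(\mathbb R^d)$, write $\omega^{(t)}=t^{-d}\omega(\cdot/t)$. For $g=(g_0,\dots,g_m)$ with entries in $L^1\cap L^\infty$, let
$$
\Lambda_\omega(g)=\iint\omega(y)\prod_{i=0}^m g_i(x-y_i)\,dy\,dx
=\int\omega(x_0-x_1,\dots,x_0-x_m)\prod_{i=0}^m g_i(x_i)\,dx_0\cdots dx_m .
$$
Hölder's inequality gives
$$|\Lambda_\omega(g)|\le\|\omega\|_1\prod_i\|g_i\|_{q_i}\quad\text{if }\sum_i1/q_i=1.\tag{1}$$

**Dyadic pieces.** For a parameter $\rho\in(0,1]$, set
$$
\psi(y)=\frac{\Omega(y')}{|y|^d}\,\frac{\mathbf 1_{[1,1+\rho]}(|y|)}{\log(1+\rho)},\qquad
\kappa=\int_1^2\psi^{(t)}\frac{dt}t,\qquad \kappa_j=\kappa^{(2^{-j})}.
$$
We take $\rho=1$ in Theorem A. In Theorem B, $\rho$ is the size of the atom under consideration.

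We have $\kappa_j(y)=\Omega(y')|y|^{-d}\beta(2^j|y|)$, where $0\le\beta\le1$, $\operatorname{supp}\beta\subset[1,4]$ and $\sum_j\beta(2^j\cdot)=1$. Let $T_{\Omega,j}$ be the operator with kernel $\kappa_j$, and write $\Lambda_j=\Lambda_{\kappa_j}$. Define
$$T^\#_\Omega(\vec f)=\sup_I\Big|\sum_{j\in I}T_{\Omega,j}(\vec f)\Big|,$$
where $I$ runs over finite intervals of integers. At most six intervals $[2^{-j},2^{2-j}]$ contain $\epsilon$ or $R$, so
$$T_\Omega^*(\vec f)\le T_\Omega^\#(\vec f)+6\sup_jT_{|\Omega|,j}(|f_1|,\dots,|f_m|).\tag{2}$$

**Linearization.** By monotone convergence, restrict to $I\subset[-J,J]$. Choose a maximizing interval $I(x)$ measurably and put $E_j=\{x:j\in I(x)\}$. For bounded, compactly supported $f_0$, set
$$f_{0,j}=f_0\mathbf 1_{E_j},\qquad f_{i,j}=f_i\quad(1\le i\le m).$$
By duality, to bound $T_\Omega^\#$ it suffices to bound
$$\Sigma=\sum_j|\Lambda_j(f_{0,j},\dots,f_{m,j})|$$
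by a multiple of $\prod_{i=0}^m\|f_i\|_{p_i}$, uniformly in $J$ and $I(\cdot)$. From now on $I(\cdot)$ is fixed, and $j$ runs over $[-J,J]$.

**Frequency blocks.** Fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Let $P_s$ be the multiplier on $\mathbb R^n$ with symbol $\varphi(2^{-s}\xi)$. Put
$$B_j(\mu)=\Lambda_j(P_{j+\mu}f_{0,j},\dots,P_{j+\mu}f_{m,j}).$$
By (1) with all $q_i=m+1$,
$$\lim_{\mu\to-\infty}B_j(\mu)=0,\qquad \lim_{\mu\to\infty}B_j(\mu)=\Lambda_j(f_{0,j},\dots,f_{m,j}).\tag{3}$$

Fix an integer $c$ with $2^c>2m$, and let $\mu<\nu$ be integers. A *block sequence of type $(\mu,\nu)$* is a sequence $g_j=(g_{0,j},\dots,g_{m,j})$ of the form
$$
\begin{aligned}
g_{a,j}&=(P_{j+\nu}-P_{j+\mu})f_{a,j},\\
g_{b,j}&=(P_{j+v_b}-P_{j+\mu-c})f_{b,j},\\
g_{i,j}&=P_{j+v_i}f_{i,j}\qquad(i\ne a,b).
\end{aligned}
$$
Here the indices $a\ne b$ and the numbers $v_i\in\{\mu-c,\mu,\nu\}$ do not depend on $j$. Its *length* is $L=\nu-\mu+c+2$.

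**Lemma 1.** *The difference $B_j(\nu)-B_j(\mu)$ is a sum of $m(m+1)$ terms $\Lambda_j(g_j)$, each given by a block sequence of type $(\mu,\nu)$.*

*Proof.* Change $P_{j+\nu}$ to $P_{j+\mu}$ one entry at a time. This gives $m+1$ terms, and the $a$-th contains $(P_{j+\nu}-P_{j+\mu})f_{a,j}$.

In that term, change the other $m$ projections to $P_{j+\mu-c}$ one at a time. This gives $m$ terms of the required form and a remainder. In the remainder, entry $a$ has spectrum in $|\xi|\ge2^{j+\mu}$. Any product of translates of the other entries has spectrum in $|\xi|\le m2^{j+\mu-c+1}<2^{j+\mu}$. So the remainder vanishes. ∎

**Lemma 2.** *For a block sequence of length $L$, we have $|g_{i,j}|\lesssim Mf_i$ for all $i$. If $\mathcal J$ is a residue class modulo $L$, $i\in\{a,b\}$ and $1<q<\infty$, then*
$$\Big\|\Big(\sum_{j\in\mathcal J}|g_{i,j}|^2\Big)^{1/2}\Big\|_q\lesssim\|f_i\|_q .$$

*Proof.* The first claim is standard. For the second, write $g_{i,j}=D_jf_{i,j}$, where $D_j=P_{j+v}-P_{j+u}$ and $0\le v-u\le L-2$.

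Every sum $\sum_{j\in\mathcal J}\pm D_j$ has the form $\sum_s\epsilon_s(P_s-P_{s-1})$ with $|\epsilon_s|\le1$. Mikhlin's theorem and Khintchine's inequality therefore prove the claim when $i\neq0$. By duality, $G=\sum_{j\in\mathcal J}D_jG_j$ satisfies $\|G\|_{q'}\lesssim\|(G_j)\|_{L^{q'}(\ell^2)}$.

The spectra are separated, so for $j\in\mathcal J$,
$$\sum_{l\in\mathcal J,\ l\le j}D_lG_l=P_{j+v+1}G.$$
Since $\{j:x\in E_j\}$ is an interval, it follows that $|\sum_{j\in\mathcal J}\mathbf 1_{E_j}D_jG_j|\lesssim MG$. The maximal theorem and duality give the case $i=0$. ∎

## 3. Shifted averages along separated scales

Let $w(x)=(1+|x|)^{-n-1}$ and $w_s=2^{sn}w(2^s\cdot)$.

**Lemma 3.** *Let $s_k=s_0+kL$, with integers $s_0$ and $L\ge1$. Let $h_k\in\mathbb R^n$ satisfy $|h_k|\le2^{-s_{k-1}}$, and put $W_kg(x)=(w_{s_k}*g)(x-h_k)$. Then, uniformly in $s_0$, $L$ and $(h_k)$,*
$$\big\|\sup_kW_k|g|\big\|_q\lesssim\|g\|_q\qquad(1<q\le\infty),$$
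$$\|(W_kg_k)\|_{L^q(\ell^u)}\lesssim\|(g_k)\|_{L^q(\ell^u)}\qquad(1<q<\infty,\ 1\le u\le\infty).$$

*Proof.* Put $r_k=2^{-s_k}$. Let $\mathcal Ng(x)$ be the supremum over $k$ of the averages of $|g|$ on $B(x-h_k,r_k)$. Fix $g\in L^1$ and $\lambda>0$. Let $\mathcal Q$ consist of the maximal dyadic cubes on which the average of $|g|$ exceeds $c_n\lambda$, where $c_n=3^{-n}|B(0,1)|$.

Suppose the average on $B(x-h_k,r_k)$ exceeds $\lambda$. This ball meets at most $3^n$ dyadic cubes of side $r_k$. One of them has average greater than $c_n\lambda$, and so lies in some $Q\in\mathcal Q$. Hence
$$\{\mathcal Ng>\lambda\}\subset\bigcup_{Q\in\mathcal Q}\ \bigcup_{k:\,r_k\le\ell(Q)}(3Q+h_k).$$
This is the chain covering used in [1].

Let $k(Q)$ be the least $k$ with $r_k\le\ell(Q)$. For $k>k(Q)$ we have $|h_k|\le r_{k-1}\le\ell(Q)$. So the whole chain lies in $(3Q+h_{k(Q)})\cup5Q$, and
$$|\{\mathcal Ng>\lambda\}|\le(3^n+5^n)\sum_{Q\in\mathcal Q}|Q|\lesssim\|g\|_1/\lambda .$$
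By interpolation, $\mathcal N$ is bounded on $L^q$ for $q>1$.

Now $w\lesssim\sum_{l\ge0}2^{-l(n+1)}\mathbf 1_{B(0,2^l)}$, and the hypothesis on $h_k$ persists when $s_k$ is replaced by $s_k-l$. Summing over $l$ proves the first inequality.

Positivity gives the second inequality for $u=\infty$. The adjoint of $W_k$ has the same form with shift $-h_k$, so duality gives $u=1$. Interpolation gives the rest. ∎

Fix $r$ with $1<r<\min(2,p_0,\dots,p_m)$, and define
$$A_sg=(w_s*|g|^r)^{1/r}.$$
From the form of $w$,
$$A_sg(x)\approx A_sg(\tilde x)\quad\text{if }|x-\tilde x|\lesssim2^{-s}.\tag{4}$$
If $g$ has spectrum in $|\xi|\le2^{s+1}$, then $g=P_{s+1}g$. Therefore
$$|g|+2^{-s}|\nabla g|\lesssim w_s*|g|\lesssim A_sg.\tag{5}$$

**Proposition 4.** *Let $(g_j)$ be a block sequence of type $(\mu,\nu)$ and length $L$. Let $\tau\le\nu$ be an integer, and let $z_0,\dots,z_m\in\mathbb R^n$ satisfy $|z_i|\le2^{L-\tau}$. Then*
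$$\sum_j\int\prod_{i=0}^m(A_{j+\tau}g_{i,j})(x-2^{-j}z_i)\,dx\lesssim L\prod_{i=0}^m\|f_i\|_{p_i}.$$

*Proof.* Normalize $\|f_i\|_{p_i}=1$. It suffices to bound the sum over one residue class $j_k=j_0+kL$ by a constant. Put
$$s_k=j_k+\tau,\qquad h_{i,k}=2^{-j_k}z_i,\qquad F_{i,k}(x)=(A_{s_k}g_{i,j_k})(x-h_{i,k}).$$
Then $|h_{i,k}|\le2^{-s_{k-1}}$.

*Step 1: maximal and square function bounds.* Apply Lemma 3 to $(Mf_i)^r$ in $L^{p_i/r}$, and to $(|g_{i,j_k}|^r)_k$ in $L^{q/r}(\ell^{2/r})$. With Lemma 2, this gives
$$\big\|\sup_kF_{i,k}\big\|_{p_i}\lesssim1\qquad(0\le i\le m),\tag{6}$$
$$\Big\|\Big(\sum_kF_{i,k}^2\Big)^{1/2}\Big\|_q\lesssim\|f_i\|_q\qquad(i\in\{a,b\},\ r<q<\infty).\tag{7}$$

*Step 2: a Carleson bound.* Suppose $i\in\{a,b\}$ and $p_i=\infty$. We claim that every dyadic cube $Q$ of side $\ell=2^{-s_l}$ satisfies
$$\sum_{k\ge l}\int_QF_{i,k}^2\lesssim|Q|.\tag{8}$$
The term $k=l$ is harmless, since $F_{i,k}\lesssim1$. For $k>l$, split $f_i=f'+f''$, where $f'$ is the restriction of $f_i$ to the $3\ell$-neighbourhood of $Q$. The quantity $F_{i,k}$ is sublinear in $f_i$, and (7) with $q=2$ handles $f'$.

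For $f''$, put $\eta_k=(2^{s_{k-1}}\ell)^{-1}=2^{-(k-1-l)L}$. Let $x\in Q$ and $|z|\le\ell$. Since $|h_{i,k}|\le\ell$, the point $x-h_{i,k}-z$ has distance at least $\ell$ from the support of $f''$. Each $P_s$ occurring in $g_{i,j_k}$ has $s\ge j_k+\mu-c\ge s_{k-1}$. Hence $f''$ contributes $O(\eta_k)$ to $g_{i,j_k}(x-h_{i,k}-z)$.

Also $\int_{|z|>\ell}w_{s_k}\lesssim\eta_k$. Thus $f''$ contributes $O(\eta_k^{1/r})$ to $F_{i,k}$ on $Q$. This is square summable over $k>l$, which proves (8).

*Step 3: summation.* Call a sequence *adapted* if its $k$-th term is constant on dyadic cubes of side $2^{-s_k}$. By (4), we may replace $(F_{i,k})_k$ by a pointwise comparable adapted sequence.

Suppose (8) holds for $i$, and let $U_k\ge0$ be adapted and nondecreasing in $k$. Write $U_k$ as the sum of its increments and apply (8) to each increment. This gives
$$\int\sum_kF_{i,k}^2U_k\lesssim\int\sup_kU_k.\tag{9}$$

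Put $H_k=\prod_{i\ne a,b}F_{i,k}$ and $1/u=1-1/p_a-1/p_b$. By (6), $\|\sup_kH_k\|_u\lesssim1$. We must bound $\int\sum_kF_{a,k}F_{b,k}H_k$.

* If $p_a,p_b<\infty$, use Cauchy–Schwarz in $k$, Hölder's inequality and (7).
* If $p_a=p_b=\infty$, then $u=1$. Use $F_{a,k}F_{b,k}\le F_{a,k}^2+F_{b,k}^2$ and (9) with $U_k=\max_{l\le k}H_l$.
* Suppose exactly one is infinite, say $p_a$. Put $V_k=F_{b,k}H_k$ and $U_k=(\sum_{l\le k}V_l^2)^{1/2}$. By (7) and Hölder's inequality, $\int\sup_kU_k\lesssim1$. Moreover $V_k^2/U_k\le2(U_k-U_{k-1})$, with $0/0=0$. By (9),
$$\int\sum_kF_{a,k}V_k\le\Big(\int\sum_kF_{a,k}^2U_k\Big)^{1/2}\Big(\int\sum_k\frac{V_k^2}{U_k}\Big)^{1/2}\lesssim1 .$$

This covers all cases. ∎

## 4. Smoothing at a single scale

For $a\ne b$, write
$$[g]=\|g_a\|_2\|g_b\|_2\prod_{i\ne a,b}\|g_i\|_\infty .$$

**Lemma 5.** *Let $\Omega$ be an atom of size $\rho$, and let $\lambda\ge1$. If $g_a$ has spectrum in $|\xi|\ge\lambda/\rho$, then*
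$$|\Lambda_\kappa(g)|\lesssim\lambda^{-1/(4m)}[g].$$

*Proof. Step 1: kernels with small Fourier transform.* Let $\gamma=2m/(m-1)$, so $\gamma'=2m/(m+1)$. We claim that if $\omega\in L^2$ is supported in a ball of radius $O(1)$, with any centre, then
$$|\Lambda_\omega(g)|\lesssim\|\widehat\omega\|_\gamma\,[g].\tag{10}$$
For Schwartz functions,
$$\Lambda_\omega(g)=\int\widehat\omega(\xi)\,\widehat g_0(-\xi_1-\dots-\xi_m)\prod_{i=1}^m\widehat g_i(\xi_i)\,d\xi.\tag{11}$$
Apply Hölder's inequality, and then Young's inequality $\|u_0*\dots*u_m\|_\infty\le\prod_i\|u_i\|_{(m+1)/m}$ with $u_i=|\widehat g_i|^{\gamma'}$. This gives
$$|\Lambda_\omega(g)|\le\|\widehat\omega\|_\gamma\prod_{i=0}^m\|g_i\|_2 .$$
By (1) and approximation, this extends to $g_i\in L^1\cap L^\infty$.

Translating $g_1,\dots,g_m$ preserves $[g]$, so we may centre the ball at the origin. Split $g_0$ over unit cubes $Q$. In each term the other functions may be restricted to a fixed dilate $CQ$. By Cauchy–Schwarz, $\sum_Q\prod_i\|g_i\|_{L^2(CQ)}\lesssim[g]$. This proves (10).

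*Step 2: splitting the kernel.* We have $|\psi|\le2\rho^{-d}$ and $\operatorname{supp}\psi\subset \overline B(\theta^0,3\rho)$. After rescaling by $\rho$, it suffices to prove
$$\int_1^2|\Lambda_{\psi^{(t)}}(g)|\,dt\lesssim\lambda^{-1/(4m)}[g]\tag{12}$$
when $|\psi|\le2$, $\psi$ is supported in $\overline B(v,3)$ for an arbitrary $v\in\mathbb R^d$, and $g_a$ has spectrum in $|\xi|\ge\lambda$.

Fix $\chi\in C_c^\infty((-4,4)^d)$ equal to $1$ on $\overline B(0,3)$, and write $e(u)=\exp(2\pi\sqrt{-1}\,u)$. A Fourier expansion on $v+[-4,4]^d$ gives
$$\psi=\sum_{\zeta\in\frac18\mathbb Z^d}c_\zeta\chi_\zeta,\qquad \chi_\zeta(y)=\chi(y-v)e(\zeta\cdot y),\qquad\sum_\zeta|c_\zeta|^2\lesssim1 .$$
Let $\eta=\lambda^{-1/4}$ and $\omega=\sum_{|c_\zeta|\le\eta}c_\zeta\chi_\zeta$. Then $\|\omega\|_2\lesssim1$ and $\|\widehat\omega\|_\infty\lesssim\eta$, so $\|\widehat\omega\|_\gamma\lesssim\eta^{1/m}$. By (10), $\omega$ contributes $O(\eta^{1/m}[g])$ to (12).

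*Step 3: the large coefficients.* Fix $\zeta$ and put $\zeta_0=-\sum_{i\ge1}\zeta_i$. For $1\le t\le2$,
$$\Lambda_{\chi_\zeta^{(t)}}(g)=\Lambda_{\chi_0^{(t)}}(G^t),\qquad G^t_i(x)=e(-\zeta_i\cdot x/t)\,g_i(x).$$
Write $G_a^t=(1-\Delta)(1-\Delta)^{-1}G_a^t$ and integrate by parts in $x_a$. The new kernel is again a function of the differences $x_0-x_i$, and its $L^1(\mathbb R^d)$ norm is $O(1)$. By (1),
$$|\Lambda_{\chi_\zeta^{(t)}}(g)|\lesssim\|(1-\Delta)^{-1}G_a^t\|_2\,\|g_b\|_2\prod_{i\ne a,b}\|g_i\|_\infty .$$
By Plancherel's theorem,
$$\int_1^2\|(1-\Delta)^{-1}G_a^t\|_2^2\,dt\lesssim\int|\widehat g_a(\xi)|^2\int_1^2\frac{dt}{(1+|t\xi-\zeta_a|)^4}\,d\xi\lesssim\lambda^{-1}\|g_a\|_2^2,$$
because the inner integral is $O(1/|\xi|)$.

Since $\sum_{|c_\zeta|>\eta}|c_\zeta|\lesssim\eta^{-1}$, the large coefficients contribute $O(\eta^{-1}\lambda^{-1/2}[g])=O(\lambda^{-1/4}[g])$. Together with Step 2, this proves (12). ∎

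**Lemma 6.** *Let $\rho=1$, let $\Omega$ be bounded with mean zero, and put $\delta=1/(4mr')$. If $\mu\ge1$ and $g_a$ has spectrum in $|\xi|\ge2^{j+\mu}$, then*
$$|\Lambda_j(g)|\lesssim2^{-\delta\mu}\|\Omega\|_\infty\int\prod_{i=0}^mA_jg_i .$$

*Proof.* By scaling, take $j=0$ and $\|\Omega\|_\infty=1$. Then $\Omega$ is an atom of size $1$. Let $\Gamma$ be the form obtained from $\Lambda_\kappa$ by applying $\mathrm{Id}-P_{\mu-1}$ to entry $a$. For the given $g$, we have $\Gamma(g)=\Lambda_\kappa(g)$.

The kernel of $\Lambda_\kappa$ is bounded and vanishes unless $\operatorname{diam}\{x_0,\dots,x_m\}\le8$. Hence the kernel of $\Gamma$ is bounded and decays rapidly in this diameter, uniformly in $\mu\ge1$.

Let $u_i$ be supported in $Q_i=z_i+[0,1)^n$, where $z_i\in\mathbb Z^n$. Put $D=\prod_{i\ge1}(1+|z_i-z_0|)$. Lemma 5 and the kernel bound give, for every $K$,
$$|\Gamma(u)|\lesssim2^{-\mu/(4m)}\prod_i\|u_i\|_\infty,\qquad|\Gamma(u)|\lesssim_KD^{-K}\prod_i\|u_i\|_1 .$$
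Multilinear Riesz–Thorin interpolation yields
$$|\Gamma(u)|\lesssim_K2^{-\delta\mu}D^{-K/r}\prod_i\|u_i\|_r.$$
Take $u_i=g_i\mathbf 1_{Q_i}$. For every $x\in Q_0$, we have $\prod_i\|u_i\|_r\lesssim D^{(n+1)/r}\prod_iA_0g_i(x)$. Choose $K$ large, integrate over $Q_0$, and sum over $z_0,\dots,z_m$. ∎

## 5. Proof of Theorem A

Take $\rho=1$. We first show that for bounded mean-zero $\Omega$ and every integer $N\ge1$,
$$\|T_\Omega^\#\|_{L^{p_1}\times\dots\times L^{p_m}\to L^p}\lesssim N\|\Omega\|_1+2^{-\delta N}\|\Omega\|_\infty.\tag{13}$$
Normalize $\|f_i\|_{p_i}=1$. By (3),
$$\Sigma\le\sum_{\mu<0}\sum_j|B_j(\mu+1)-B_j(\mu)|+\sum_j|B_j(N)-B_j(0)|+\sum_{\mu\ge N}\sum_j|B_j(\mu+1)-B_j(\mu)|.$$
By Lemma 1, it suffices to estimate $\sum_j|\Lambda_j(g_j)|$ for block sequences of three types.

**Low frequencies: type $(\mu,\mu+1)$ with $\mu<0$.** For $|y|\le4$, the mean value theorem, (4) and (5) give
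$$\Big|\prod_ig_{i,j}(x-2^{-j}y_i)-\prod_ig_{i,j}(x)\Big|\lesssim2^\mu\prod_iA_{j+\mu+1}g_{i,j}(x).$$
Use $\int\kappa=0$, and then Proposition 4 with $\tau=\mu+1$ and $z_i=0$. This gives $\sum_j|\Lambda_j(g_j)|\lesssim2^\mu\|\Omega\|_1$.

**The main block: type $(0,N)$.** By (5),
$$\sum_j|\Lambda_j(g_j)|\lesssim\int|\kappa(y)|\sum_j\int\prod_i(A_{j+N}g_{i,j})(x-2^{-j}y_i)\,dx\,dy.$$
Here $L=N+c+2$ and $|y_i|\le4\le2^{L-N}$. Proposition 4 with $\tau=N$ and $z_i=y_i$ bounds the right side by $CN\|\Omega\|_1$.

**High frequencies: type $(\mu,\mu+1)$ with $\mu\ge N$.** Apply Lemma 6, and then Proposition 4 with $\tau=0$ and $z_i=0$. This gives $\sum_j|\Lambda_j(g_j)|\lesssim2^{-\delta\mu}\|\Omega\|_\infty$.

Summing over $\mu$ proves (13).

Now let $\Omega\in L\log L$. By homogeneity, assume $\int|\Omega|\log(e+|\Omega|)\le1$. Put
$$S_1=\{|\Omega|\le2\},\qquad S_l=\{2^{l-1}<|\Omega|\le2^l\}\quad(l\ge2).$$
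Let $\Omega_l$ be $\Omega\mathbf 1_{S_l}$ minus its average over $S$. Then $\Omega=\sum_l\Omega_l$ in $L^1$, with $\|\Omega_l\|_\infty\le2^{l+1}$ and $\|\Omega_l\|_1\le2\int_{S_l}|\Omega|$. Apply (13) to $\Omega_l$ with $N=\lceil2l/\delta\rceil$. Since $p\ge1$,
$$\|T_\Omega^\#\|\le\sum_l\|T^\#_{\Omega_l}\|\lesssim\sum_l\Big(l\int_{S_l}|\Omega|+2^{-l}\Big)\lesssim1.$$

Finally, let $\widetilde\Omega$ be $|\Omega|$ minus its average. Then
$$\sup_jT_{|\Omega|,j}(|f_1|,\dots,|f_m|)\le T^\#_{\widetilde\Omega}(|f_1|,\dots,|f_m|)+C\|\Omega\|_1\prod_{i=1}^mMf_i .$$
The bound just proved applies to $\widetilde\Omega$, since $\|\widetilde\Omega\|_{L\log L}\lesssim\|\Omega\|_{L\log L}$. Theorem A now follows from (2). ∎

## 6. Proof of Theorem B

Now $1<p_i<\infty$ for all $0\le i\le m$. Since $T^*_\Omega$ is countably subadditive in $\Omega$, it suffices to prove a uniform bound when $\Omega$ is an atom of size $\rho$. In particular $\|\Omega\|_1\lesssim1$.

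**Step 1: positive maximal operators.** For $0\le a\le m$, define
$$\mathcal M_a(G)(x)=\sup_j\int|\kappa_j(y)|\prod_{i\ne a}|G_i(x+y_a-y_i)|\,dy .$$
The directional maximal operator $M^vG(x)=\sup_{R>0}R^{-1}\int_0^R|G(x+tv)|\,dt$ is bounded on $L^q$ for $q>1$, uniformly in $v\in\mathbb R^n$.

Put $u_i=p_i/p_a'$, so that $\sum_{i\ne a}1/u_i=1$. With $\theta_0=0$, polar coordinates and Hölder's inequality give
$$\mathcal M_a(G)\lesssim\int_S|\Omega(\theta)|\prod_{i\ne a}\big(M^{\theta_a-\theta_i}|G_i|^{u_i}\big)^{1/u_i}\,d\theta .$$
Since $p_i/u_i=p_a'>1$,
$$\|\mathcal M_a(G)\|_{p_a'}\lesssim\prod_{i\ne a}\|G_i\|_{p_i}.\tag{14}$$
The case $a=0$ controls the last term of (2). It remains to bound $\Sigma$.

**Step 2: a bound uniform in frequency.** Let $(g_j)$ be a block sequence of type $(\mu,\mu+1)$. Put $G_i=(\sum_j|g_{i,j}|^2)^{1/2}$ for $i\in\{a,b\}$, and $G_i=\sup_j|g_{i,j}|$ otherwise. The length is $c+3$, so Lemma 2 gives $\|G_i\|_{p_i}\lesssim\|f_i\|_{p_i}$. With $0/0=0$,
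$$|g_{a,j}(x_a)g_{b,j}(x_b)|\le\frac{|g_{a,j}(x_a)|^2}{G_a(x_a)}G_b(x_b)+G_a(x_a)\frac{|g_{b,j}(x_b)|^2}{G_b(x_b)}.$$
Insert this into $\Lambda_j$, sum over $j$, and use (14):
$$\sum_j|\Lambda_j(g_j)|\le\int G_a\,\mathcal M_a(G)+\int G_b\,\mathcal M_b(G)\lesssim\prod_i\|f_i\|_{p_i}.\tag{15}$$
This holds for every tuple in $(1,\infty)^{m+1}$ whose reciprocals sum to $1$.

**Step 3: decay away from $2^\mu\rho=1$.** Put
$$\Theta_\mu=\min\{2^\mu\rho,\ (2^\mu\rho)^{-1/(4m)}\}.$$
We claim that $|\Lambda_j(g_j)|\lesssim\Theta_\mu[g_j]$. If $2^\mu\rho\ge1$, this is Lemma 5 after rescaling.

If $2^\mu\rho<1$, write $y=t\theta$, where $t\le2^{2-j}$. Since $\Omega$ has mean zero, we may subtract $\prod_ig_{i,j}(x-t\theta^0_i)$ from the product in the integrand. For $\theta\in\operatorname{supp}\Omega$ and $q\in\{2,\infty\}$, Bernstein's inequality gives
$$\|g_{i,j}(\cdot-t\theta_i)-g_{i,j}(\cdot-t\theta_i^0)\|_q\lesssim2^\mu\rho\,\|g_{i,j}\|_q.$$
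Telescoping the product and applying Hölder's inequality proves the claim.

By Cauchy–Schwarz in $j$ and Lemma 2,
$$\sum_j|\Lambda_j(g_j)|\lesssim\Theta_\mu\|f_a\|_2\|f_b\|_2\prod_{i\ne a,b}\|f_i\|_\infty.\tag{16}$$

**Step 4: interpolation.** Fix unimodular numbers $\alpha_j$. The expression $\sum_j\alpha_j\Lambda_j(g_j)$ is multilinear in $(f_0,\dots,f_m)$. For sufficiently small $\vartheta>0$, the relations
$$\frac1{p_i}=\frac{1-\vartheta}{q_i}+\frac\vartheta2\mathbf 1_{\{a,b\}}(i)$$
define exponents $q_i\in(1,\infty)$ with $\sum_i1/q_i=1$. Interpolate between (15) at $(q_i)$ and (16), and take the supremum over $(\alpha_j)$. This gives
$$\sum_j|\Lambda_j(g_j)|\lesssim\Theta_\mu^\vartheta\prod_i\|f_i\|_{p_i}.$$
The sum $\sum_{\mu\in\mathbb Z}\Theta_\mu^\vartheta$ is bounded independently of $\rho$. By (3) and Lemma 1, $\Sigma\lesssim\prod_i\|f_i\|_{p_i}$. ∎

## 7. Proof of Proposition C

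**Part 1.** Fix $\xi^0\in S$. Given $t_k\to\infty$, put
$$\delta_k=\frac1{t_k\log t_k},\qquad Z_k=\{\theta\in S:\delta_k/2<|\theta\cdot\xi^0|\le\delta_k\}.$$
Choose $t_k$ so that $0<\delta_k<1/2$, the sets $Z_k$ are disjoint, $\sum1/\log t_k<\infty$, and $\sum\delta_k\Phi(t_k)<\infty$. Note that $|Z_k|\approx\delta_k$. Define
$$\Omega=\sum_kt_k\mathbf 1_{Z_k}-C\,\mathbf 1_{\{|\theta\cdot\xi^0|>1/2\}},$$
with $C$ chosen to give mean zero. Then $\Omega$ is even and integrable, and $\int\Phi(|\Omega|)<\infty$.

By the classical formula for even kernels, the Fourier transform of $\mathrm{p.v.}\,\Omega(y')|y|^{-d}$ is the locally integrable function
$$\sigma(\xi)=\int_S\Omega(\theta)\log\frac1{|\xi'\cdot\theta|}\,d\theta .$$
The negative part of $\Omega$ contributes a bounded function. Since $\sum t_k\delta_k\log(1/\delta_k)=\infty$, Fatou's lemma shows that $\sigma(\xi)\to+\infty$ as $\xi\to\xi^0$.

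Put $\xi_0^0=-\sum_{i\ge1}\xi_i^0$ and $\widehat f_i=\varphi((\cdot-\xi^0_i)/\epsilon)$ for $0\le i\le m$. Then $\prod_{i=0}^m\|f_i\|_{p_i}\approx\epsilon^{mn}$. Formula (11), with $\sigma$ in place of $\widehat\omega$, shows that
$$\epsilon^{-mn}\int f_0\,T_\Omega(f_1,\dots,f_m)\to\infty\quad\text{as }\epsilon\to0.$$
So $T_\Omega$ is unbounded.

**Part 2.** Let $V=\{(x,\dots,x):x\in\mathbb R^n\}$, and let $e_1$ be the first coordinate vector of $\mathbb R^n$. Take
$$\Omega_\epsilon(\theta)=\operatorname{sgn}(\theta_1\cdot e_1)\,\mathbf 1_{\{\operatorname{dist}(\theta,V)\le\sqrt m\,\epsilon\}},\qquad f_i=\mathbf 1_{B(0,\epsilon)}.$$
The function $\Omega_\epsilon$ is odd, and $\|\Omega_\epsilon\|_{L\log L}\lesssim\epsilon^{(m-1)n}\log(1/\epsilon)$. For small $\epsilon$, we have $T_{\Omega_\epsilon}(\vec f)\gtrsim\epsilon^{mn}$ on $B(3e_1,1)$. The inequality of Theorem A would therefore imply $\epsilon^n\lesssim\epsilon^{n/p}\log(1/\epsilon)$, which is false for $p<1$. ∎
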